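# Absolute continuity for fat solenoidal attractors without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the SRB measure of $T(x,y)=(Ex,Cy+f(x))$ on $\mathbb T^u\times\mathbb R^d$. For all $u,d$ and every volume-expanding pair $(E,C)$, it is absolutely continuous for a $C^1$-open and $C^\infty$-dense set of $f$, and for almost every continuous $f$. For each real analytic $f$ we give an explicit criterion for absolute continuity, sharp except in an equality case. We also answer a question of Leclerc and Ren: an area-expanding analytic skew product of the annulus has an absolutely continuous SRB measure unless its attractor is a single graph.

## 1. Introduction

Let $E$ be an integer $u\times u$ matrix whose eigenvalues have modulus greater than $1$, and put $N=|\det E|$. Let $C\in GL_d(\mathbb R)$ have spectral radius less than $1$, and let $f:\mathbb T^u\to\mathbb R^d$ be continuous. The map
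$$T(x,y)=(Ex,\;Cy+f(x))$$
has a unique invariant probability $\mu$ that projects to Lebesgue measure on $\mathbb T^u$. This is its SRB measure. If $N|\det C|<1$, it is singular for every $f$.

### Previous results

*Generic $f$.* Assume $N|\det C|>1$.

- For $u=d=1$, Tsujii [Ts] proved absolute continuity for generic $f\in C^2$. Avila, Gouëzel and Tsujii [AGT] proved Sobolev regularity of the density.
- For $u\ge d$, Bocker and Bortolotti [BB, Theorems A and B] proved absolute continuity on a nonempty open set of pairs $(C,f)$. They proved it for almost every $f\in C^2$ under the extra condition $\|C\|<\|E^{-1}\|^{-1}N^{-1/(u-d+1)}$. Regularity in this setting is studied in [BBC].
- For $u=1$ and arbitrary $d$ and $C$, Galli, Passaglia and Ulliana [GPU] proved absolute continuity, with Sobolev regularity, on an open full-measure subset of $C^r$, where $r>(d+3)/2$.

*Individual $f$.* Shen [Sh] proved absolute continuity for $u=d=1$ and $f$ the sine function. For general analytic $f$, Ren [R1, R2] computed the dimension of $\mu$ when $u=d=1$, and for irrationally rotating conformal contractions of the plane. Leclerc and Ren [LR] proved Fourier decay for nonlinear analytic skew products of the annulus. They ask [LR, §1.1] whether area expansion forces absolute continuity when the attractor is not a graph.

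### New results

The first theorem removes both the condition $u\ge d$ and the norm condition of [BB]. It also removes the restrictions on the base and on smoothness in the absolute continuity theorem of [GPU].

**Theorem 1.** Let $u,d\ge1$ and $E$ be arbitrary. Let $\mathcal C$ be the set of $C\in GL_d(\mathbb R)$ with spectral radius less than $1$ and $N|\det C|>1$.

(a) There is an open set $\mathcal U\subset\mathcal C\times C^1(\mathbb T^u,\mathbb R^d)$ on which $\mu$ is absolutely continuous. For every $C\in\mathcal C$ and $r\in\{1,2,\dots,\infty\}$, the set $\{f\in C^r:(C,f)\in\mathcal U\}$ is open and dense in $C^r$.

(b) For every $C\in\mathcal C$ there is a finite-dimensional space $\mathcal T$ of trigonometric polynomials with the following property. For every continuous $f$, the SRB measure for $f+\phi$ is absolutely continuous for Lebesgue-almost every $\phi\in\mathcal T$.

For analytic $f$ no perturbation is needed. Put $A=E^{\mathsf T}$, $\mathcal P=\mathbb Z^u\setminus A\mathbb Z^u$, and
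$$b(k)=\sum_{j\ge0}C^j\hat f(A^jk)\in\mathbb C^d\qquad(k\in\mathcal P).$$
For an $A$-invariant subspace $L\subset\mathbb Q^u$ let $N(L)=|\det(A|_L)|$, with $N(0)=1$. For a $C$-invariant subspace $W\subsetneq\mathbb R^d$, possibly zero, let $L_W$ be the smallest $A$-invariant subspace of $\mathbb Q^u$ containing every $k\in\mathcal P$ with $b(k)\notin W\otimes\mathbb C$. Define
$$J(W)=N(L_W)\,\bigl|\det(C\text{ on }\mathbb R^d/W)\bigr|.$$

**Theorem 2.** Let $f$ be real analytic. If $J(W)>1$ for every $C$-invariant $W\subsetneq\mathbb R^d$, then $\mu$ is absolutely continuous. If $J(W)<1$ for some such $W$, then the support of $\mu$ has zero volume.

An *eigencovector* of $C$ is a nonzero real-linear map $\eta:\mathbb R^d\to\mathbb C$ with $\eta C=\lambda\eta$ for some $\lambda\in\mathbb C$.

**Corollary 3.** Suppose the characteristic polynomial of $E$ is irreducible over $\mathbb Q$, as it is when $u=1$. Let $N|\det C|>1$ and let $f$ be real analytic. Then exactly one of the following holds:

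1. $\mu$ is absolutely continuous.
2. $\eta f=\psi\circ E-\lambda\psi$ for some eigencovector $\eta$ with eigenvalue $\lambda$ and some analytic $\psi:\mathbb T^u\to\mathbb C$.

For example, the Smale–Williams map $(x,w)\mapsto(\ell x,\lambda w+e^{2\pi ix})$ has an absolutely continuous SRB measure whenever $\ell^{-1/2}<|\lambda|<1$. The threshold is sharp. For $\ell=3$, [GPU] obtain the range $\sqrt{2/3}<\lambda<1$.

The last theorem answers the question of Leclerc and Ren. It requires area expansion only on average.

**Theorem 4.** Let $I=[-1,1]$ and let $T(x,y)=(\tau(x),g(x,y))$ be a real analytic map of $\mathbb T\times I$ into itself, with $|\tau'|>1$ and $0<|\partial_yg|<1$. Suppose its SRB measure satisfies $\int\log|\det DT|\,d\mu>0$. Then either $\mu$ is absolutely continuous, or the attractor is the graph of an analytic function.

Two things are not proved here. Theorem 2 does not decide the case $\min_WJ(W)=1$, which for fixed $E$ can occur only for a Lebesgue-null set of matrices $C$. We also obtain no $L^2$ or Sobolev bound on the density, so the earlier regularity results are not superseded.

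### Method

The SRB measure is an average of volume measures on unstable graphs. If it is singular, a theorem of De Philippis and Rindler [DR] implies that a typical point determines part of the slope of the graphs through it. In the plane this goes back to Alberti [Al]. In the analytic case we iterate this observation, and find that the point determines part of its own past. Volume expansion limits how much of the past a point can determine, through Ruelle's inequality for folding entropy [Ru, Li].

## 2. Singular measures made of smooth graphs

Let $\mathbb G$ be a Carnot group of dimension at least $2$, and let $X_1,\dots,X_q$ be a left-invariant basis of its first layer. We need only two examples. In both, Haar measure is Lebesgue measure.

- $\mathbb R^n$, with the coordinate vector fields.
- The jet group $\mathbb J^k$, $k\geq 0$, with coordinates $(t,y_0,\dots,y_k)$ and fields
$$X_1=\partial_t+\sum_{j<k}y_{j+1}\partial_{y_j},\qquad X_2=\partial_{y_k}.$$
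Its product is $(t,y)(t',y')=(t+t',y'')$, where $y''_j=y'_j+\sum_{i\ge j}y_i\,(t')^{i-j}/(i-j)!$.

We use the following classical fact; see [Fo, §§1–2] and [St, Chapters I and XIII].

**(F)** There are kernels $\mathcal K_i\in L^1_{\rm loc}(\mathbb G)$ such that $s=\sum_i(X_is)*\mathcal K_i$ for all $s\in C_c^\infty$, and the operators $v\mapsto(X_jv)*\mathcal K_i$ are of weak type $(1,1)$.

Here the $\mathcal K_i$ are right-invariant first derivatives of the fundamental solution of $\sum X_i^2$, and the operators are Calderón–Zygmund operators.

The next proposition is due to De Philippis and Rindler [DR] in $\mathbb R^n$. Their argument was carried to Carnot groups in [DMMPR]. We include a proof along the same lines.

**Proposition 2.1.** Let $\nu$ be a finite positive measure on an open set $O\subset\mathbb G$. Let $M$ be a bounded Borel field of $q\times q$ matrices such that $\sum_jX_j(M_{ij}\nu)=0$ in distributions on $O$, for each $i$. Then the restriction of $\nu$ to $\{\det M\ne0\}$ is absolutely continuous.

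*Proof.* Suppose not. By Lusin's theorem there is a compact Lebesgue-null set $Q\subset O$ with $\nu(Q)>0$ on which $M$ is continuous and invertible.

We use the Carnot–Carathéodory metric. For small $r$, choose a maximal $r$-separated set $\{z_a\}\subset Q$. The balls $B(z_a,r)$ cover $Q$. The balls $B_a=B(z_a,2r)$ lie in $O$ and have overlap bounded independently of $r$. Put
$$e_a=\nu(B_a\setminus Q)+\int_{B_a\cap Q}|M-M(z_a)|\,d\nu,\qquad \delta(r)=r+\sum_ae_a.$$
Then $\delta(r)\to0$ as $r\to0$. The sum $\sum_a\bigl(\nu(B_a\cap Q)+e_a/\delta(r)\bigr)$ is bounded, whereas $\sum_a\nu(B(z_a,r)\cap Q)\ge\nu(Q)$. So, with $c$ independent of $r$, some $a$ satisfies
$$m:=\nu(B(z_a,r)\cap Q)>0,\qquad \nu(B_a\cap Q)\le cm,\qquad e_a\le c\,\delta(r)m.$$

On $B_a$ write $M(z_a)^{-1}M\nu=\mathrm{Id}\cdot\nu|_Q-(\varepsilon_{ij})$. The measures $\varepsilon_{ij}$ have total variation $O(e_a)$, and
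$$X_i(\nu|_Q)=\sum_jX_j\varepsilon_{ij}\quad\text{on }B_a.$$
Translate and dilate $B_a$ onto $B(0,2)$, and divide the measures by $m$. Multiply them by a fixed nonnegative cutoff in $C_c^\infty(B(0,2))$ that equals $1$ on $B(0,1)$. Finally, convolve on the left with a sufficiently narrow nonnegative mollifier; this commutes with the $X_i$.

Along a sequence $r\to0$ we obtain smooth functions $s_n\ge0$, $v^n_{ij}$ and $w^n_i$, supported in $B(0,3)$, such that
$$X_is_n=\sum_jX_jv^n_{ij}+w^n_i,$$
$$\int s_n\ge1,\qquad \mathrm{Leb}(\operatorname{supp}s_n)\to0,\qquad \|v^n_{ij}\|_1\to0,\qquad \sup_n\|w^n_i\|_1<\infty.$$
The terms $w_i^n$ come from derivatives of the cutoff. The supports of the $s_n$ can be made small because $Q$ is compact and null.

By (F), $s_n=s_n'+s_n''$, where
$$s_n'=\sum_{i,j}(X_jv^n_{ij})*\mathcal K_i,\qquad s_n''=\sum_iw^n_i*\mathcal K_i.$$
We have $s_n'\to0$ in distributions, and also in measure by the weak type estimate. Since $s_n\to0$ in measure, $s_n''\to0$ in measure.

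The sequence $s_n''$ is precompact in $L^1_{\rm loc}$, because the translates of $\mathcal K_i$ by a compact set form a compact subset of $L^1_{\rm loc}$. Hence $s_n''\to0$ in $L^1_{\rm loc}$. Therefore $s_n\to0$ in distributions, contradicting $\int s_n\ge1$. ∎

For a bounded random linear map $G:\mathbb R^m\to V$ into a Euclidean space, put
$$\widetilde G=G-\mathbb E[G\mid\mathcal F],\qquad \operatorname{Cov}(G\mid\mathcal F)=\mathbb E[\widetilde G\widetilde G^*\mid\mathcal F]\in\operatorname{End}(V).$$

**Lemma 2.2.** Let $(\Omega,P)$ be a standard Borel probability space, and let $p$ be a random variable with values in a standard Borel space. Let $O\subset\mathbb R^m$ be a bounded open box. Let $\Phi:\Omega\times O\to\mathbb R^d$ be measurable and $C^1$ in $t\in O$, with bounded derivative. Write $\Phi_t=\Phi(\cdot,t)$, and let $\mathcal E_t$ be the event that $\operatorname{Cov}(D_t\Phi\mid p,\Phi_t)$ is invertible.

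Then, for almost every $t$, the measure $(p,\Phi_t)_*(P|_{\mathcal E_t})$ is absolutely continuous with respect to $p_*P\otimes\mathrm{Leb}$.

*Proof.* First suppose $p$ is constant. Let $\nu$ be the image of $P\otimes dt$ under $z=(t,\Phi)$, and let $P_z$ be the conditional law of $\omega$ given $z$. Let $h$ range over the indicators of a countable algebra generating the Borel sets of $\Omega$. Define vector fields on $O\times\mathbb R^d$ by
$$v_{h,i}(z)=\int h(\omega)\,\bigl(e_i,\partial_{t_i}\Phi(\omega,t)\bigr)\,dP_z(\omega).$$
For a test function $\varphi$,
$$\int\nabla\varphi\cdot v_{h,i}\,d\nu=\int h(\omega)\int_O\partial_{t_i}\bigl[\varphi(t,\Phi(\omega,t))\bigr]\,dt\,dP=0.$$
So $v_{h,i}\nu$ is divergence-free. Apply Proposition 2.1 to each of the countably many choices of $m+d$ such fields. It shows that $\nu$ is absolutely continuous on the set where the $v_{h,i}$ span $\mathbb R^{m+d}$.

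If a covector $(\xi,\eta)$ annihilates all $v_{h,i}(z)$, then $\xi+\eta D_t\Phi=0$ holds $P_z$-almost surely. If the conditional covariance at $z$ is invertible, this forces $\eta=0$ and then $\xi=0$. Thus the fields span at every such $z$.

For general $p$, fix a Borel disintegration of $P\otimes dt$ over $(p,t,\Phi)$, and apply the above conditionally on $p$. On the Borel set where the covariance is invertible, the joint law is then absolutely continuous with respect to $p_*P\otimes dt\otimes\mathrm{Leb}$. For almost every $t$, the chosen disintegration restricts to a disintegration of $P$ over $(p,\Phi_t)$. Fubini's theorem completes the proof. ∎

**Lemma 2.3.** Let $O$ be a bounded open interval. Let $\theta:\Omega\times O\to\mathbb R$ be measurable and $C^\infty$ in $t$, with each derivative bounded. Suppose the image of $P\otimes dt$ under $(t,\theta)$ is singular in the plane. Then every derivative $\theta^{(k)}$ is almost everywhere a Borel function of $(t,\theta)$.

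*Proof.* The law $\nu$ of the jet $z=(t,\theta,\dots,\theta^{(k)})\in\mathbb J^k$ is singular, since its planar projection is. For a test function $\varphi$ we have
$$\tfrac d{dt}\varphi(z)=(X_1\varphi)(z)+\theta^{(k+1)}(X_2\varphi)(z).$$
As in the previous proof, the vectors $v_h(z)=\int h\cdot(1,\theta^{(k+1)})\,dP_z$ therefore satisfy $X_1(v_h^1\nu)+X_2(v_h^2\nu)=0$.

By Proposition 2.1, they fail to span $\mathbb R^2$ at $\nu$-almost every $z$. At such $z$, the variable $\theta^{(k+1)}$ is $P_z$-almost surely constant. So it is a function of the $k$-jet, and the lemma follows by induction on $k$. ∎

## 3. The solenoid

From now on
$$\Omega=\{\omega=(x_0,x_1,\dots):x_i\in\mathbb T^u,\ Ex_{i+1}=x_i\}.$$
This is a compact connected abelian group. Let $P$ be its Haar measure. The automorphism $\sigma\omega=(Ex_0,x_0,x_1,\dots)$ preserves $P$ and is mixing. The group $\mathbb R^u$ acts by the translations $\omega+t=(x_i+E^{-i}t)_i$, with dense orbits. We write $DF(\omega)$ for the derivative of $t\mapsto F(\omega+t)$ at $0$.

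The dual group is $\Gamma=\bigcup_nA^{-n}\mathbb Z^u$, with characters $\chi_{A^{-n}k}(\omega)=e^{2\pi ik\cdot x_n}$. They satisfy
$$\chi_\gamma\circ\sigma=\chi_{A\gamma},\qquad \chi_\gamma(\omega+t)=e^{2\pi i\gamma\cdot t}\chi_\gamma(\omega).$$

For an $A$-invariant subspace $L\subset\mathbb Q^u$, put $\Gamma_L=\Gamma\cap L$ and $\Delta_L=\mathbb Z^u+\Gamma_L$. Let $p_L:\Omega\to Y_L$ be the quotient map onto the group dual to $\Delta_L$. Thus $p_0=x_0$, and $p_{\mathbb Q^u}$ is the identity.

**Lemma 3.1.**

(i) If $\Sigma\subset\Gamma$ spans $L$ and $A^{-1}\Sigma\subset\Sigma$, then $\Sigma\cup\mathbb Z^u$ generates $\Delta_L$.

(ii) $[\Delta_L\cap A^{-n}\mathbb Z^u:\mathbb Z^u]=N(L)^n$ and $[\Delta_L:A\Delta_L]=N/N(L)$.

*Proof.* Put $\Lambda=\mathbb Z^u\cap L$, so that $\Gamma_L=\bigcup_nA^{-n}\Lambda$.

(i) The group generated by $\Sigma$ contains $m\Lambda$ for some $m\ge1$, and hence contains $m\Gamma_L$. The group $\Gamma_L/m\Gamma_L$ is finite, and $A$ acts on it as an automorphism, say of order $q$. Each $\gamma\in\Gamma_L$ is therefore congruent modulo $m\Gamma_L$ to $A^{qn}\gamma$, which lies in $\mathbb Z^u$ for large $n$.

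(ii) We have $\Delta_L\cap A^{-n}\mathbb Z^u=\mathbb Z^u+A^{-n}\Lambda$, so the first index equals $[A^{-n}\Lambda:\Lambda]$. For the second, $A\Gamma_L=\Gamma_L$, and $\Delta_L/\Gamma_L\cong\mathbb Z^u/\Lambda$ is a lattice in $\mathbb Q^u/L$. ∎

A *series* is a function
$$F=\sum_{i\ge1}B^{i-1}g(x_i):\Omega\to V,$$
where $V$ is a finite-dimensional real vector space, $B\in GL(V)$ has spectral radius less than $1$, and the *generator* $g$ is continuous. Equivalently, $F$ is the bounded solution of
$$F\circ\sigma=BF+g(x_0).\tag{1}$$
If $g$ is $C^1$, then $DF$ is a series whose operator is $M\mapsto BME^{-1}$. We call $F$ *analytic* if $g$ is. In that case the functions $t\mapsto F(\omega+t)$ extend to uniformly bounded holomorphic functions on a fixed complex neighbourhood of $\mathbb R^u$.

Let $S$ be the series with operator $C$ and generator $f$, and put $Z=(x_0,S)$. Then $Z\circ\sigma=T\circ Z$ and $\mu=Z_*P$.

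Each $\gamma\in\Gamma\setminus\mathbb Z^u$ is uniquely of the form $A^{-n}k$ with $n\ge1$ and $k\in\mathcal P$. Expanding $g$ in characters gives
$$\hat F(A^{-n}k)=B^{n-1}b_F(k),\qquad b_F(k)=\sum_{j\ge0}B^j\hat g(A^jk).\tag{2}$$
Hence $\{\gamma\notin\mathbb Z^u:\hat F(\gamma)\ne0\}$ is mapped into itself by $A^{-1}$. Its rational span $L(F)$ is $A$-invariant, and $F$ factors through $p_{L(F)}$. By (2), $L_W=L(S\bmod W)$.

**Lemma 3.2.** Let $F$ be a series, and let $\mathcal B\subset V$ be a ball containing its values. For each $x$ and $n$, the set $F(\{x_0=x\})$ is covered by $N(L(F))^n$ translates of $B^n\mathcal B$. In particular, if $N(L(F))|\det B|<1$, then the image of $(x_0,F)$ has zero volume in $\mathbb T^u\times V$.

*Proof.* Put $L=L(F)$ and $K_n=\{x_n=0\}$. The annihilator of $K_n+\ker p_L$ is $A^{-n}\mathbb Z^u\cap\Delta_L$. By Lemma 3.1(ii), the fibre $\{x_0=x\}$ consists of $N(L)^n$ cosets of $K_n+\ker p_L$.

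The function $F$ is invariant under $\ker p_L$. Moreover
$$F=\sum_{i\le n}B^{i-1}g(x_i)+B^nF\circ\sigma^{-n},$$
and the finite sum is constant on each coset of $K_n$. ∎

**Lemma 3.3.** Let $F:\Omega\to V$ be continuous, with continuous derivative $DF$. On the event that $\operatorname{Cov}(DF\mid p_L,F)$ is invertible, the law of $(p_L,F)$ is absolutely continuous with respect to $\mathrm{Haar}\otimes\mathrm{Leb}$.

*Proof.* Apply Lemma 2.2 with $p=p_L$ and $\Phi(\omega,t)=F(\omega+t)$. Translation by $t$ preserves $P$ and induces a translation of $Y_L$. So for every $t$, the measure in Lemma 2.2 is a translate of the one for $t=0$. ∎

All $\sigma$-algebras below are taken modulo null sets. Call $\mathcal F$ *admissible* if $x_0$ is $\mathcal F$-measurable, and $\varphi\circ\sigma$ is $\mathcal F$-measurable whenever $\varphi$ is. By (1), the $\sigma$-algebra generated by $x_0$ and a series is admissible.

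**Lemma 3.4.** Let $\mathcal F$ be admissible. Let $G:\Omega\to\operatorname{Hom}(\mathbb R^m,V)$ be bounded and measurable, with $G\circ\sigma=BGR+g(x_0)$ for invertible $B$ and $R$. Then the range of $\operatorname{Cov}(G\mid\mathcal F)$ is almost surely equal to a fixed $B$-invariant subspace $W$. Moreover $\widetilde G$ maps into $W$ almost surely, so $G\bmod W$ is $\mathcal F$-measurable.

*Proof.* Let $W(\omega)$ be the range, and let $\Pi(\omega)$ be the orthogonal projection onto $W(\omega)^\perp$. Then $\Pi$ is $\mathcal F$-measurable and $\Pi\widetilde G=0$. So $\Pi G$ is $\mathcal F$-measurable.

Composing with $\sigma$ and using the equation for $G$, we see that $(\Pi\circ\sigma)BG$ is $\mathcal F$-measurable. Hence $(\Pi\circ\sigma)B\widetilde G=0$, which gives $BW(\omega)\subset W(\sigma\omega)$. By ergodicity $\dim W$ is a constant $k$, and the inclusion is an equality.

It remains to show that $W$ is constant when $k>0$. Let $w(\omega)\in\mathbb P(\bigwedge^kV)$ represent $W(\omega)$. Let $\kappa$ be its law, and let $V'$ be the linear span of the support of $\kappa$. Along a subsequence $n_j$, the restrictions of $\bigwedge^kB^{n_j}$ to $V'$, normalised to have norm one, converge to some $M\ne0$.

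The event $\{w\not\subset\ker M\}$ has positive probability, and on it $w\circ\sigma^{n_j}\to Mw$. For continuous $\varphi$, mixing gives $\varphi(w\circ\sigma^n)\to\int\varphi\,d\kappa$ weakly in $L^2$. So $\varphi(Mw)=\int\varphi\,d\kappa$ almost surely on this event. Taking a countable dense family of $\varphi$ shows that $\kappa$ is a point mass. ∎

## 4. Entropy

Partition $\mathbb T^u$ into $N$ Borel sets, each mapped bijectively onto $\mathbb T^u$ by $E$. Let $\alpha(\omega)$ be the index of the set containing $x_1$. Then $(x_0,\alpha)$ and $x_1$ determine each other, and $H(\alpha\mid x_0)=\log N$.

If random variables $Y_n$, with values in a separable metric space, converge almost surely to $Y$, then
$$\limsup_nH(\alpha\mid Y_n)\le H(\alpha\mid Y).\tag{3}$$
Indeed, $H(\alpha\mid Y)$ is the infimum of $\mathbb E[-\log q_\alpha(Y)]$ over continuous probability vectors $q$ with entries bounded away from zero. Each of these expectations is continuous under almost sure convergence.

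The next lemma is Ruelle's inequality [Ru, Li] in our setting. We give a direct proof, valid for continuous $f$.

**Lemma 4.1.** $H(\alpha\mid Z)\ge\log(N|\det C|)$.

*Proof.* Let $U$ be uniform on $[0,1]^d$ and independent of $\omega$. Let $a_n$ be the conditional differential entropy of $S+C^nU$ given $x_0$. The $a_n$ are finite. They are bounded above because the variables are uniformly bounded. Hence $\liminf(a_n-a_{n-1})\le0$.

We have
$$S+C^nU=f(x_1)+C\,(S\circ\sigma^{-1}+C^{n-1}U),$$
and $(x_1,S\circ\sigma^{-1})$ has the law of $(x_0,S)$. So the differential entropy of $S+C^nU$ given $x_1$ is $a_{n-1}+\log|\det C|$. Computing the mutual information of $\alpha$ and $S+C^nU$ given $x_0$ in two ways yields
$$\log N-H(\alpha\mid x_0,S+C^nU)=a_n-a_{n-1}-\log|\det C|.$$
Let $n\to\infty$ and use (3). ∎

## 5. The slope of an analytic series determines its past

**Proposition 5.1.** Let $\mathcal F$ be admissible and let $F$ be an analytic series. If $DF$ is $\mathcal F$-measurable, then so is $p_{L(F)}$.

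*Proof.* Let $L_*$ be the sum of all $A$-invariant subspaces $L$ for which $p_L$ is $\mathcal F$-measurable. By Lemma 3.1(i), $p_{L_*}$ is $\mathcal F$-measurable. Suppose, for a contradiction, that $L(F)\not\subset L_*$.

Call a function $\varphi:\Omega\to\mathbb C$ *bad* if:

- it is a nonzero analytic series whose operator is multiplication by a complex number $\lambda$;
- its Fourier support is disjoint from $\mathbb Z^u\cup L_*$;
- $D\varphi$ is $\mathcal F$-measurable.

*Step 1: a bad function exists.* Let $F^\flat$ be the series with the same operator $B$ as $F$, and with generator
$$\sum_{k\in\mathcal P\setminus L_*}b_F(k)e^{2\pi ik\cdot x}.$$
This generator is analytic: $|A^jk|\ge c|k|$ for all $j\ge0$, so $b_F(k)$ decays exponentially.

The generator has no frequencies in $A\mathbb Z^u$, so $F^\flat$ has none in $\mathbb Z^u$. By (2), $F^\flat$ is obtained from $F$ by deleting the frequencies in $\mathbb Z^u\cup L_*$, and $F^\flat\ne0$. The function $D(F-F^\flat)$ factors through $p_{L_*}$. Hence $DF^\flat$ is $\mathcal F$-measurable.

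The complex span of the Fourier coefficients of $F^\flat$ is nonzero and $B$-invariant, by (2). Let $\eta$ be a nonzero complex-linear functional on this span with $\eta B=\lambda\eta$. Then $\eta F^\flat$ is bad.

*Step 2: the multiplier can be made small.* Let $\vartheta<1$ be the spectral radius of $E^{-1}$. Given a bad $\varphi$ with multiplier $\lambda$, we construct a bad function with multiplier $\lambda'$ satisfying $|\lambda'|\le\vartheta|\lambda|$.

Put $L=L(\varphi)\ne0$. Let $G=\nabla\varphi$ be $D\varphi$ written as a column vector. It is an analytic series with operator $B_1=\lambda A^{-1}$ and Fourier coefficients $2\pi i\hat\varphi(\gamma)\gamma$. Let $V\subset\mathbb C^u$ be the real span of its values. Then $V+iV=L\otimes\mathbb C$.

Since $G$ has no frequencies in $\mathbb Z^u$, we have $\mathbb E[G\mid x_0]=0$. By (1), its generator is $\mathbb E[G\circ\sigma\mid x_0]$, which takes values in $V$. Thus $V$ is $B_1$-invariant, and $G$ is a $V$-valued series with $L(G)=L$.

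The map $\lambda A^{-1}$ on $L\otimes\mathbb C$ is a quotient of the complexification of $B_1|_V$. All eigenvalues of that complexification have modulus at most $\vartheta|\lambda|<1$. Consequently
$$N(L)\,\bigl|\det{}_{\mathbb R}(B_1|_V)\bigr|\le|\lambda|^{\dim L}<1.$$
By Lemma 3.2, the law of $(x_0,G)$ is singular on $\mathbb T^u\times V$.

Apply Lemma 3.4 to $DG$ and the $\sigma$-algebra generated by $(x_0,G)$, which is contained in $\mathcal F$. By Lemma 3.3, the resulting subspace $W$ is not all of $V$. Choose a nonzero real-linear $\eta':V\to\mathbb C$ that vanishes on $W$ and satisfies $\eta'B_1=\lambda'\eta'$.

Then $\eta'G$ is a nonzero analytic series, and its derivative is $\mathcal F$-measurable. Its frequencies are, up to sign, frequencies of $\varphi$. So it is bad, and $|\lambda'|\le\vartheta|\lambda|$.

*Step 3: a small multiplier is impossible.* By Steps 1 and 2 there is a bad $\varphi$ with $N|\lambda|<1$.

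Suppose $G$ is an $\mathcal F$-measurable analytic series whose operator $B_2$ has spectral radius less than $1/N$. Let $\eta$ be any real-valued linear functional. By Lemma 3.2, the values of $\eta G$ on a fibre of $x_0$ are covered by $N^n$ intervals of length $O(\|B_2^n\|)$. So $(x_0,\eta G)$ has a singular law.

By Lemma 3.3, the scalar $\operatorname{Cov}(\eta DG\mid x_0,\eta G)$ vanishes almost surely. As $\eta$ was arbitrary, $DG$ is $\mathcal F$-measurable. Its operator again has spectral radius less than $1/N$.

Starting from $G=D\varphi$, we conclude that $D^j\varphi$ is $\mathcal F$-measurable for all $j\ge1$. Let $\psi\in L^2(P)$ be orthogonal to $L^2(\mathcal F)$. The analytic function
$$t\mapsto\int\varphi(\omega+t)\overline{\psi(\omega)}\,dP=\sum_\gamma\hat\varphi(\gamma)\overline{\hat\psi(\gamma)}e^{2\pi i\gamma\cdot t}$$
has all derivatives of positive order equal to zero at $t=0$, so it is constant. The sum converges absolutely, so its coefficients with $\gamma\ne0$ vanish.

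It follows that $\chi_\gamma\in L^2(\mathcal F)$ whenever $\hat\varphi(\gamma)\ne0$. By Lemma 3.1(i), $p_{L(\varphi)}$ is $\mathcal F$-measurable. Hence $L(\varphi)\subset L_*$, which is impossible for a bad function. ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* If $J(W)<1$, Lemma 3.2 applied to $S\bmod W$ shows that $Z(\Omega)$ has zero volume.

For the other assertion, let $\mathcal F$ be generated by $Z$, and let $W$ be the subspace that Lemma 3.4 associates with $DS$. If $W=\mathbb R^d$, then $\mu$ is absolutely continuous by Lemma 3.3. It therefore suffices to assume $W\ne\mathbb R^d$ and prove $J(W)\le1$.

The derivative of $S\bmod W$ is $\mathcal F$-measurable. Put $L=L_W$ and $p=p_L$. By Proposition 5.1, $p$ is $\mathcal F$-measurable.

Choose a linear projection $\pi:\mathbb R^d\to W$ and put $F=\pi S$. The function $S-F$ depends only on $S\bmod W$, so it factors through $p$. Hence $Z'=(p,F)$ also generates $\mathcal F$. Moreover
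$$F\circ\sigma=C|_WF+g(p)$$
for a continuous $g:Y_L\to W$.

Since $\widetilde{DS}$ maps into $W$, we have $\widetilde{DF}=\widetilde{DS}$. So $\operatorname{Cov}(DF\mid\mathcal F)$ is invertible on $W$. By Lemma 3.3, the law of $Z'$ has a density $\rho$ on $Y_L\times W$. If $W=0$, take $\rho=1$ and $\det(C|_W)=1$.

By Lemma 3.1(ii), $\sigma$ induces a surjective endomorphism $\sigma_L$ of $Y_L$ whose kernel has order $N/N(L)$. The map
$$T'(p,y)=(\sigma_Lp,\;C|_Wy+g(p))$$
satisfies $T'\circ Z'=Z'\circ\sigma$. It is finite-to-one, with constant Jacobian
$$J'=\frac N{N(L)}\,|\det(C|_W)|.$$
Invariance gives $\rho(z)=\sum_{T'z'=z}\rho(z')/J'$ almost everywhere. Given $Z'=z$, the predecessor $Z'\circ\sigma^{-1}$ therefore equals $z'$ with probability $\rho(z')/(J'\rho(z))$.

This predecessor generates the same $\sigma$-algebra as $Z\circ\sigma^{-1}$, hence the same as $(\alpha,Z)$. Thus
$$H(\alpha\mid Z)=\mathbb E\bigl[\log J'+\log\rho(Z')-\log\rho(Z'\circ\sigma^{-1})\bigr]=\log J'.$$
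For the last equality, note that the integrand is nonnegative with finite mean. So the coboundary in it is integrable. An integrable coboundary has mean zero, by truncation and dominated convergence.

Lemma 4.1 now gives $N|\det C|\le J'$. This is the inequality $J(W)\le1$. ∎

*Proof of Corollary 3.* By irreducibility, each $L_W$ is $0$ or $\mathbb Q^u$. If $L_W=\mathbb Q^u$, then $J(W)\ge N|\det C|>1$. So if $\mu$ is not absolutely continuous, then $L_W=0$ for some $W\subsetneq\mathbb R^d$.

Choose an eigencovector $\eta$ vanishing on $W$. Then $\eta S=\psi(x_0)$ for some $\psi$, which is analytic because $S$ is analytic along orbits of $\mathbb R^u$. Equation (1) gives alternative 2.

Conversely, alternative 2 gives $\eta S=\psi(x_0)$ by telescoping. Then $\mu$ is carried by the null set $\{\eta y=\psi(x)\}$. ∎

Alternative 2 implies $\eta b(k)=0$ for all $k\in\mathcal P$. For the Smale–Williams map, $b(1)$ and $b(-1)$ span $\mathbb C^2$, so this alternative never occurs.

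## 7. Proof of Theorem 1

*Part (a).* Let $\mathcal U$ be the set of $(C,f)\in\mathcal C\times C^1$ such that
$$H(\alpha\mid x_0,\eta DS)<\log(N|\det C|)\quad\text{for every unit eigencovector }\eta\text{ of }C.\tag{4}$$

*Absolute continuity.* Suppose $\mu$ is not absolutely continuous. By Lemmas 3.3 and 3.4, $DS\bmod W$ is a function of $Z$ for some invariant $W\subsetneq\mathbb R^d$. Let $\eta$ be a unit eigencovector vanishing on $W$. Then
$$H(\alpha\mid x_0,\eta DS)\ge H(\alpha\mid Z)\ge\log(N|\det C|)$$
by Lemma 4.1. So $(C,f)\notin\mathcal U$.

*Openness.* Suppose $(C_n,f_n)\to(C,f)$, and that (4) fails for $(C_n,f_n)$ with eigencovector $\eta_n$. Along a subsequence, $\eta_n$ converges to a unit eigencovector $\eta$ of $C$, and $\eta_nDS_n\to\eta DS$ uniformly. By (3), condition (4) fails for $(C,f)$.

*Density.* The set $\mathcal P$ is the complement of a proper subgroup of $\mathbb Z^u$, so it contains a basis $k_1,\dots,k_u$ of $\mathbb Q^u$. Since $N\mathbb Z^u\subset A\mathbb Z^u$, the vectors
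$$k_{ij}=(1+jN)k_i\qquad(1\le i\le u,\ 1\le j\le d)$$
lie in $\mathcal P$. They are distinct, even up to sign.

Changing $\hat f(k_{ij})$ by $v$, and $\hat f(-k_{ij})$ by $\bar v$, changes $b(k_{ij})$ by $v$ and leaves the other $b(k_{i'j'})$ unchanged. So the trigonometric polynomials for which $b(k_{i1}),\dots,b(k_{id})$ is a basis of $\mathbb C^d$ for every $i$ are dense in $C^r$.

For such $f$ and any eigencovector $\eta$, formula (2) gives $L(\eta S)=\mathbb Q^u$. Apply Proposition 5.1 to $\eta S$ and the admissible $\sigma$-algebra generated by $(x_0,\eta DS)$. It shows that this $\sigma$-algebra is the full one. The entropy in (4) is therefore zero, and $(C,f)\in\mathcal U$.

*Part (b).* Consider the compact set of pairs $(\omega,\omega')$ with $x_0=x_0'$ and $x_1\ne x_1'$. For such a pair and an eigenvalue $\lambda$ of $C$, define a complex measure on $\mathbb T^u$ by
$$m=\sum_{i\ge1}\lambda^{i-1}(\delta_{x_i}-\delta_{x_i'}).$$

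We claim that $m\neq0$. Since $E$ is injective on periodic points, one of $x_1,x_1'$ is not periodic, say $x_1$. A nonperiodic point occurs at most once in any backward orbit. So $m(\{x_1\})$ is either $1$, or $1-\lambda^{i-1}$ for some $i\ge2$. In both cases it is nonzero.

Each Fourier coefficient of $m$ depends continuously on the pair. By compactness there is a finite symmetric set of frequencies on which no such $\hat m$ vanishes identically. Let $\mathcal T$ be the space of $\mathbb R^d$-valued trigonometric polynomials with these frequencies.

Write $S_\phi$ for the series with operator $C$ and generator $\phi$. Define $G(\omega)\in\operatorname{Hom}(\mathcal T,\mathbb R^d)$ by $G(\omega)\phi=S_\phi(\omega)$. For an eigencovector $\eta$ with eigenvalue $\lambda$,
$$\eta S_\phi(\omega)-\eta S_\phi(\omega')=\int\eta\phi\,dm.$$
By the choice of $\mathcal T$, the pair $(x_0,\eta G)$ therefore determines $x_1$.

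Fix a continuous $f$ and any $\phi\in\mathcal T$. Let $\mathcal F$ be generated by $(x_0,S_{f+\phi})$. Lemma 3.4 applies to $G$, with $B=C$ and $R=\mathrm{Id}$.

If the resulting subspace $W$ were proper, then $\eta G$ would be $\mathcal F$-measurable for some eigencovector $\eta$. This would give $H(\alpha\mid\mathcal F)=0$, contrary to Lemma 4.1. Hence $\operatorname{Cov}(G\mid x_0,S_{f+\phi})$ is almost surely invertible, for every $\phi$.

Now apply Lemma 2.2 on boxes in $\mathcal T$, with $p=x_0$ and $\Phi(\omega,\phi)=S_f(\omega)+G(\omega)\phi$. ∎

## 8. Proof of Theorem 4

Let $\ell$ be the degree of $\tau$, and write $g_x=g(x,\cdot)$. A topological conjugacy between $\tau$ and $x\mapsto\ell x$ identifies the space of backward $\tau$-orbits with the solenoid $\Omega$ for $E=\ell$. We use this identification only for its group structure and its $\mathbb R$-action. The coordinates $x_i$ now refer to $\tau$.

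In this section $P$ denotes the natural extension of the absolutely continuous invariant probability $\rho\,dx$ of $\tau$. Its conditional measures $P_x$ given $x_0=x$ are Markov, with backward transition probabilities
$$q(x_1)=\frac{\rho(x_1)}{\rho(x_0)\,|\tau'(x_1)|}.$$
The intervals $I_n(\omega)=g_{x_1}\circ\dots\circ g_{x_n}(I)$ shrink to a point $S(\omega)$. The function $S$ is continuous and satisfies $S\circ\sigma=g(x_0,S)$. With $Z=(x_0,S)$, the attractor is $Z(\Omega)$ and $\mu=Z_*P$.

Along each $\mathbb R$-orbit, parametrised by the lifted base coordinate, $S$ is real analytic with uniform bounds. This is standard: the inverse branches of $\tau$ and the fibre maps also contract on small complex neighbourhoods (see [LR, §2.2]). In particular, if $S$ depends only on $x_0$, then the attractor is an analytic graph.

Assume that $S$ does not depend only on $x_0$, and that $\mu$ is not absolutely continuous. We shall prove $\int\log|\det DT|\,d\mu\le0$. The absolutely continuous part of $\mu$ is invariant, because $T$ is a local diffeomorphism. By ergodicity, $\mu$ is therefore singular.

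*Step 1: $S$ has no nonzero period in $K=\ker p_0$.* This is a nonlinear version of the separation condition (H) of [RS, GS].

Suppose $k_0\in K\setminus\{0\}$ and $S(\cdot+k_0)=S$. For $k\in K$, let
$$\mathcal Z_k=\{\omega:S(\omega+k)=S(\omega)\}.$$
This set is closed. It is nonempty, since $S(\cdot+k)-S$ has Haar mean zero and $\Omega$ is connected.

Each $g_x$ is injective, so $\sigma\mathcal Z_k=\mathcal Z_{\sigma k}$. Each $\mathcal Z_{\sigma^nk}$ is invariant under translation by $k_0$. Hence $\mathcal Z_k$ is invariant under the group generated by the elements $\sigma^{-n}k_0$, $n\ge0$.

That group is dense. Otherwise some $\gamma\ne0$ would satisfy $\chi_{\ell^{-n}\gamma}(k_0)=1$ for all $n\geq0$. Lemma 3.1(i) would then make every character trivial on $k_0$.

So $\mathcal Z_k=\Omega$ for all $k\in K$. This means that $S$ depends only on $x_0$, contrary to our assumption.

*Step 2: $Z$ is injective on a set of full measure.* Let $O$ be the circle with one point removed, and fix $x_*\in O$. Continuation of inverse branches identifies $\{x_0\in O\}$ with $\{x_0=x_*\}\times O$. By bounded distortion, $P$ is equivalent to $P_{x_*}\otimes dx$ in these coordinates.

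Lemma 2.3 shows that, on a Borel set of full measure, $Z$ determines all derivatives of $S$ along the orbit. Suppose $\omega,\omega'$ lie in this set and $Z(\omega)=Z(\omega')$. Analytic continuation gives $S(\omega+t)=S(\omega'+t)$ for all $t\in\mathbb R$. Since orbits are dense, $\omega'-\omega\in K$ is a period of $S$. By Step 1, $\omega=\omega'$.

*Step 3: injectivity excludes average area expansion.* We follow the Ledrappier–Young argument in the form used by Feng and Hu [FH].

For finite measures $\nu,\nu'$ on $\mathbb R$, the interval covering lemma gives
$$\nu\{y:\nu(I')<s\,\nu'(I')\text{ for some closed interval }I'\ni y\}\le2s\,\nu'(\mathbb R).\tag{5}$$
If $\nu\perp\nu'$, it follows in the usual way that $\nu'(I')/\nu(I')\to0$ as $I'\ni y$ shrinks, for $\nu$-almost every $y$.

Put $\mu_x=S_*P_x$ and $\nu_{x'}=q(x')\,(g_{x'})_*\mu_{x'}$. Then $\mu_x=\sum_{\tau x'=x}\nu_{x'}$. Given $x_0=x$, the pair $(x_1,S)$ has law $\sum_{\tau x'=x}\delta_{x'}\otimes\nu_{x'}$. By Step 2, the measures $\nu_{x'}$ with $\tau x'=x$ are mutually singular for almost every $x$. Hence
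$$w_n:=\frac{\nu_{x_1}(I_n)}{\mu_{x_0}(I_n)}\longrightarrow1\quad\text{almost surely}.$$
We have $w_n\le1$, and (5) gives $P(w_n<s)\le2|\ell|s$. So the variables $\log w_n$ are uniformly integrable, and $\mathbb E\log w_n\to0$.

Let $a_n=\mathbb E[-\log\mu_{x_0}(I_n)]$. It is finite, since $\mu_{x_0}(I_n)\ge q(x_1)\cdots q(x_n)$. From the identity
$$\nu_{x_1}(I_n(\omega))=q(x_1)\,\mu_{x_1}\bigl(I_{n-1}(\sigma^{-1}\omega)\bigr)$$
we get $a_n-a_{n-1}=\mathbb E[-\log q(x_1)]+\mathbb E\log w_n$. Therefore
$$\frac{a_n}n\longrightarrow\int\log|\tau'|\,d\mu.$$

On the other hand, (5) with $\nu'=\mathrm{Leb}|_I$ gives $P\bigl(\mu_{x_0}(I_n)<s|I_n|\bigr)\le4s$. Together with bounded distortion in the fibres, this yields
$$a_n\le\mathbb E[-\log|I_n|]+O(1)=-n\int\log|\partial_yg|\,d\mu+O(1).$$
Dividing by $n$, we obtain $\int\log|\tau'\,\partial_yg|\,d\mu\le0$. This contradicts the hypothesis. ∎
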